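\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{obs}{Observation}
\newcommand{\la}{\operatorname{la}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\hull}[1]{\langle #1\rangle}

\begin{document}

\title{Partitioning edges of a graph into\\ $\Delta/2+O((\log\log\Delta)^2)$ linear forests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every graph of maximum degree $\Delta$ has linear arboricity at most $\Delta/2+O((\log\log\Delta)^2)$. More generally, every digraph with in- and out-degrees at most $k$ is the union of $k+O((\log\log k)^2)$ directed linear forests. This improves on the error terms $O(\sqrt{\Delta}\log^4\Delta)$ [Lang and Postle, 2023] and $O(\log n)$ for $n$-vertex graphs [Christoph et al., 2025] in the Linear Arboricity Conjecture.
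\end{abstract}

\section{Introduction}

Call a graph a \emph{linear forest} if it is a union of vertex-disjoint paths. Following Harary~\cite{Harary}, we write $\la(G)$ for the least number of linear forests into which the edges of $G$ can be partitioned. If $G$ has maximum degree $\Delta$, then $\la(G)\ge\Delta/2$. Akiyama, Exoo and Harary predicted in 1980 that this bound is always nearly attained.

\begin{conjecture}[Linear Arboricity Conjecture~\cite{AEH}]\label{lac}
Every graph $G$ of maximum degree $\Delta$ satisfies $\la(G)\le\lceil(\Delta+1)/2\rceil$.
\end{conjecture}

The conjecture holds for planar graphs~\cite{Wu,WW}. For planar graphs of odd maximum degree $\Delta\ge9$, Bonamy, Czy\.zewska, Kowalik and Pilipczuk~\cite{BCKP} showed that one of the forests can even be taken to be a matching.

This paper is about arbitrary graphs, where the task has been to bound the excess $\la(G)-\Delta/2$. Alon~\cite{Alon} proved that it is $o(\Delta)$. This was improved to $O(\Delta^{2/3}\log^{1/3}\Delta)$ by Alon and Spencer~\cite{AS}, and to $O(\Delta^{2/3-\alpha})$, for some $\alpha>0$, by Ferber, Fox and Jain~\cite{FFJ}. The two best bounds in the literature are due to Lang and Postle, and to Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser.

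\begin{theorem}[\cite{LP,CDGHMM}]\label{th:known}
Every $n$-vertex graph $G$ of maximum degree $\Delta$ satisfies $\la(G)\le\Delta/2+O(\sqrt\Delta\log^4\Delta)$ and $\la(G)\le\Delta/2+O(\log n)$.
\end{theorem}

For the fractional relaxation, \cite{CDGHMM} gives the excess $O(\log\Delta)$. A logarithm is what one expects from a random construction: a random permutation of $\Delta$ points has about $\log\Delta$ cycles, and each cycle has to lose an edge. We show that the excess is far smaller, whatever the number of vertices.

\begin{theorem}\label{th:main}
Every graph $G$ of maximum degree $\Delta\ge3$ satisfies $\la(G)\le\Delta/2+O((\log\log\Delta)^2)$.
\end{theorem}

Theorem~\ref{th:main} improves both bounds of Theorem~\ref{th:known}, as well as the fractional bound. We obtain it from a statement about digraphs. A \emph{directed linear forest} is a union of vertex-disjoint directed paths. Partitions into such forests were introduced by Nakayama and P\'eroche~\cite{NP}, and Shi and Hu~\cite{SH} extended the bound of Lang and Postle to them.

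\begin{theorem}\label{th:dir}
If all in- and out-degrees of a digraph are at most $k$, where $k\ge3$, then its arcs can be partitioned into $k+O((\log\log k)^2)$ directed linear forests.
\end{theorem}

Theorem~\ref{th:main} follows, because every graph has an orientation with in- and out-degrees at most $\lceil\Delta/2\rceil$. Since a linear forest splits into two matchings, we also get mixed partitions of the kind studied in~\cite{BCKP}.

\begin{corollary}
For every integer $0\le a\le\Delta/2$, the edges of a graph of maximum degree $\Delta\ge3$ can be partitioned into $a$ linear forests and $\Delta-2a+O((\log\log\Delta)^2)$ matchings.
\end{corollary}

The proof of Theorem~\ref{th:dir} grows many forests at once. Each forest carries an almost perfect fractional matching between the ends and the starts of its paths, with weights about $1/d$. In one step we give the paths random labels from $\{1,\dots,L\}$, where $L$ is a small power of $d$, and join them along arcs that increase the label. No cycle appears, and $d$ drops to $2d/L$. The main point is that a step costs each vertex only $O(1)$ edges, in all the forests together.

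Three things make this possible. First, an arc may increase the label by $1$, $2$ or $3$, so that errors in different layers can cancel. Second, a local feedback process balances the set of ends that remain free. Third, we regard the remaining degree errors as charges and remove them by a flow, after showing that the random choices damage no cut too much.

Random vertex partitions have been used for this problem in~\cite{AS,ATW,FFJ}, and in~\cite{FFJ} the edges inside the parts serve to join up paths. Passing to smaller and smaller sets of free ends is in the spirit of iterative absorption~\cite{KKO}. Preservation of cuts under sampling goes back to Karger~\cite{Karger}, and was applied to perfect matchings in~\cite{GKK}. We encode cuts by small fingerprints, as Kleitman and Winston~\cite{KW} and Sapozhenko~\cite{Sap} did for other families of sets. The combination of the local lemma with a dyadic decomposition is borrowed from Harvey~\cite{Harvey}.

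\section{Preliminaries}

Graphs are finite and simple. Digraphs have no loops and no parallel arcs, but may have opposite arcs. We write $[L]=\{1,\dots,L\}$, and $\|\cdot\|$ is the maximum norm. All implied constants are absolute.

Every vertex of a digraph has two \emph{ports}, an out-port and an in-port. An arc joins the out-port of its tail to the in-port of its head, so a digraph is a simple bipartite graph on the ports. When we denote an arc by $wu$, then $w$ is its out-port and $u$ is its in-port. Put $\sigma(v)=1$ for out-ports and $\sigma(v)=-1$ for in-ports.

For a function $\varphi$ on the arcs, $\varphi(v)$ is its sum over the arcs at the port $v$, and $\dv\varphi(v)=\sigma(v)\varphi(v)$. The value of a function on a set is the sum of its values on the elements. By $\partial U$ we denote the set of arcs with exactly one port in $U$. For every set $U$ of ports and every function $f$ on the ports,
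\begin{equation}\label{eq:div}
|(\dv\varphi)(U)|\le\sum_{e\in\partial U}|\varphi(e)|,\qquad
\sum_v f(v)\dv\varphi(v)=\sum_{wu}\varphi(wu)\bigl(f(w)-f(u)\bigr).
\end{equation}

\begin{lemma}\label{lem:flow}
Let $y$ be a nonnegative function on the arcs inside a set $W$ of ports, and let $\eta,\varepsilon>0$. Suppose that $b\colon W\to\mathbb R$ satisfies $|b(U)|\le\eta\,y(\partial U)+\varepsilon|U|$ for all $U\subseteq W$. Then there is $\varphi$ with $|\varphi|\le\eta y$ and $\|b-\dv\varphi\|\le\varepsilon$.
\end{lemma}

\begin{proof}
Give each arc $e$ capacity $\eta y(e)$ in both directions, and each port $v$ supply $b(v)$. Add a node of supply $-b(W)$, joined to each port with capacity $\varepsilon$ in both directions. By the max-flow min-cut theorem there is a flow with these supplies.
\end{proof}

We use four known inequalities. For (a) and (b) see~\cite{McD}, for (c) see~\cite[Theorem 10.24]{OD}, and (d) is Finner's inequality~\cite{Finner}.

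\begin{lemma}\label{lem:conc}
Let $\xi_1,\dots,\xi_n$ be independent random variables and let $Z$ be a function of them.
\begin{itemize}
\item[(a)] If $Z=\sum\xi_i$, $\xi_i\in[0,a]$ and $\E Z\le\mu$, then $\Pr(|Z-\E Z|>t)\le2\exp\bigl(-\frac{t^2}{a(2\mu+t)}\bigr)$.
\item[(b)] If changing $\xi_i$ changes $Z$ by at most $a_i$, then $\Pr(|Z-\E Z|>t)\le2\exp(-2t^2/\sum a_i^2)$.
\item[(c)] If the $\xi_i$ are uniform on $[L]$ and $Z$ is a sum of functions of two variables each, then $\Pr(|Z|>t\sqrt{\E Z^2})\le\exp(-t/(3L))$ for $t\ge6L$.
\item[(d)] Let $f_j$ be nonnegative functions of the $\xi_i$, and let $w_j\ge0$. Suppose that, for each $i$, the numbers $w_j$ for which $f_j$ depends on $\xi_i$ have sum at most $1$. Then $\E\prod f_j^{w_j}\le\prod(\E f_j)^{w_j}$.
\end{itemize}
\end{lemma}

The following form of the Lov\'asz Local Lemma allows events of unbounded size.

\begin{lemma}\label{lem:lll}
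Let $M\ge2$ and $L\ge10\log M$. Consider finitely many events determined by independent variables, each event having a positive integer \emph{size}. Suppose that an event of size $s$ has probability at most $\exp(-Ls)$ and involves at most $sM$ variables, and that each variable is involved in at most $M^s$ events of size $s$. Then with positive probability none of the events occurs.
\end{lemma}

\begin{proof}
Put $x_A=\exp(-Ls/2)$ for an event $A$ of size $s$. The sum of $x_A$ over the events involving one variable is at most $\sum_{s\ge1}M^{-4s}\le1/(2M)$. Hence $x_A\prod_B(1-x_B)\ge\exp(-Ls/2-s)\ge\Pr(A)$, where $B$ runs over the events that share a variable with $A$. The general local lemma~\cite{AS} applies.
\end{proof}

\section{Proof of Theorem~\ref{th:dir}}

Fix $c=10^{-4}$ and a sufficiently large constant $d_0$. Let $G$ be a digraph in which all in- and out-degrees are equal to $k\ge d_0$.

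\subsection{States}

A \emph{colour} consists of a spanning directed linear forest $F$ of $G$, a set $W$ of \emph{live} ports that are not covered by $F$, and nonnegative \emph{weights} $x$ on the arcs. Only arcs with two live ports may have positive weight. A family of colours is a \emph{state of order $d$ and tolerance $\beta$} if the following hold.
\begin{itemize}
\item[(S1)] The forests are arc-disjoint, and an arc that has positive weight in some colour lies in no forest.
\item[(S2)] In every colour, all positive weights lie in $[(1-\beta)/d,(1+\beta)/d]$, and $1-\beta\le x(v)\le1$ for every live port $v$.
\item[(S3)] Every port is live in at most $(1+\beta)d$ colours.
\end{itemize}
The state is \emph{sparse} if every arc has positive weight in at most $d^{1-c/3}$ colours. The \emph{loss} of a port $v$ is the sum of $1-x(v)$ over the colours whose forests do not cover $v$.

To define the \emph{initial state}, choose a prime $p\in[k^{c/2}/2,k^{c/2}]$ and a multiple $N\in[k^{4/5},2k^{4/5}]$ of $p(p-1)$. Put
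\[
L=p^2,\qquad K=(1-3/p)\,k/N,\qquad m=\lfloor(1-1/L)K\rfloor .
\]
Then $(1-5/p)k\le mN\le k$. Take $mN$ colours, each with a forest without arcs, with all ports live, and with weight $1/k$ on every arc. This state has order $k$ and tolerance $0$, and all losses are zero.

\begin{lemma}\label{lem:step}
Consider either the initial state, or a sparse state of order $d\ge d_0$ and tolerance $\beta\le1/20$. In the first case put $d=k$ and $\beta=0$, and in the second put $L=\lceil d^{c^2}\rceil$. Then there is a sparse state with the same number of colours, of order $2d/L$ and tolerance $\beta+1/L$, in which the loss of every port has increased by at most an absolute constant.
\end{lemma}

The proof of Lemma~\ref{lem:step} occupies Section~\ref{sec:step}.

\subsection{Iterating the step}

Start from the initial state and apply Lemma~\ref{lem:step} until the order falls below $d_0$. A step replaces $d$ by at most $d^{1-c^2/2}\le d/2$, so there are $O(\log\log k)$ steps. It adds at most $d^{-c^2}$ to the tolerance, which therefore stays below $1/20$ if $d_0$ is large.

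At the end every port has loss $O(\log\log k)$ and is live in at most $2d_0$ colours. Hence it is covered by all but $O(\log\log k)$ of the $mN$ forests. The arcs outside these forests form a digraph whose in- and out-degrees are at most
\begin{equation}\label{eq:left}
k'=k-mN+O(\log\log k)\le k^{1-c/3}.
\end{equation}

The same conclusion holds if the degrees of $G$ are only bounded by $k$, because $G$ is then contained in a $k$-regular digraph. Indeed, add arcs $e_1,\dots,e_t$, possibly loops or parallel arcs, to make all degrees equal to $k$. Take copies of $G$ indexed by $\Z_{t+1}$, and let a copy of $e_i$ lead from copy $j$ to copy $j+i$ for every $j$.

Let $k+f(k)$ be the largest number of forests needed for a digraph with degrees at most $k$. We have shown that $f(k)\le f(k')+O(\log\log k)$ for $k\ge d_0$, with $k'$ as in~\eqref{eq:left}. For $k<d_0$ we have $f(k)\le k$: by K\H onig's theorem the arcs split into $k$ unions of disjoint directed paths and cycles, and each of these splits into two forests. The recursion has depth $O(\log\log k)$, so $f(k)=O((\log\log k)^2)$. This proves Theorem~\ref{th:dir}. \qed

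\section{Proof of Lemma~\ref{lem:step}}\label{sec:step}

In the initial case, group the colours into $N$ \emph{teams} of $m$ colours. In the sparse case, each colour is a team by itself, and we put $m=1$ and $K=L^{20}$. In both cases
\begin{equation}\label{eq:par}
d^{c^2}\le L\le d^{c},\qquad L^{20}\le K\le d^{1/5},\qquad m\le(1-1/L)K .
\end{equation}
The colours of a team are treated identically until the very end. Unless we sum over teams or colours, the notation refers to one fixed team. Put $\rho=2/L$, $d'=\rho d$ and $J=\lceil\log d\rceil$. We always apply Lemma~\ref{lem:lll} with $M=\exp(O(\log^2d))$, and events have size $1$ unless stated otherwise.

A \emph{strand} is a path of $F$, possibly a single vertex, that has a live port. It has at most one live port of each kind. First set to zero the weight of every arc that joins the two live ports of one strand. This increases each loss by at most $4$.

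Now $0.9\le x(v)\le1$ for all live ports, and all positive weights lie in $[1/(2d),2/d]$. Two ports are \emph{neighbours} if an arc of positive weight joins them, and distances refer to this relation. A live port has at most $2d$ neighbours. They lie on distinct strands, none of which is its own.

\subsection{Labels}

Every strand will get a \emph{label} in $[L]$ and a \emph{type} in $\{0,\dots,2J\}$. Its live ports inherit both, and $\ell(v)$ denotes the label of $v$. An out-port with label at least $L-1$, or an in-port with label at most $2$, is \emph{waiting}. The other live ports are \emph{ready}. We call the set of waiting ports and the set of ready ports the two \emph{parts}. Ready ports will be matched in this step, and waiting ports will stay live.

Define an $L\times L$ matrix $g$ by
\[
g(a,b)=\begin{cases}
L/2&\text{if } a\ge L-1,\ b\le2,\\
2L/3&\text{if } (a,b)\in\{(1,3),(L-2,L)\},\\
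L/3&\text{for all other pairs with } a\le L-2,\ b\ge3,\ b-a\in\{1,2,3\},\\
0&\text{otherwise.}
\end{cases}
\]
Every row and every column of $g$ has average $1$. The bipartite graph formed by its nonzero entries has exactly two components, one for each part. For a matrix $\kappa$, let $x\kappa$ be the function $wu\mapsto x(wu)\kappa(\ell(w),\ell(u))$, and put $\hat x=xg$. Arcs between different parts have $\hat x=0$. An arc between ready ports with $\hat x>0$ increases the label.

Types are chosen independently of each other and of the labels. Type $0$ has probability $1/2$, and each other type has probability $1/(4J)$. In the sparse case all labels are independent and uniform, and we put $a_0=3$.

In the initial case the strands are the vertices, and the labels of different teams are correlated. Write the block $1,\dots,p-1$ down $p$ times. Insert a zero in $p-4$ of the gaps between blocks, and add two zeros at each end. Let $\bar a\in\Z_p$ be the $a$-th term of this sequence, and let $a_0$ be the position of one of the inserted zeros. Each residue occurs $p$ times. If $g(a,b)>0$ and $a\le L-2$, then $\bar a\ne\bar b$.

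Assign each of the $p(p-1)$ invertible affine maps of $\Z_p$ to equally many teams. Give every vertex an independent uniform \emph{class} in $\Z_p$. Then, independently for each team and each vertex, choose the label uniformly among the $p$ values $a$ for which the map of the team sends $\bar a$ to the class of the vertex. Within one team, the labels are again independent and uniform.

\begin{obs}\label{obs:class}
In the initial case, an arc between waiting ports joins vertices of the same class, and an arc between ready ports with $\hat x>0$ joins vertices of different classes. This remains true if some labels $a_0$ are changed to $1$ or $L$.
\end{obs}

\subsection{Charges}

A \emph{charge} is a real function on $W$. It is \emph{$\gamma$-routable} if it equals $\dv\varphi$ for some $\varphi$ with $|\varphi|\le\gamma x$. We move charges by three kinds of nonnegative linear operators.

The operator $P$ sends the charge of each port to its neighbours in proportion to the weights. Thus
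\[
(Pb)(v)=\sum_z f_v(z)b(z),\qquad\text{where } f_v(z)=x(zv)/x(z)\le3/d.
\]
Next, $S=P\bigl((I+P)/2\bigr)^T$, where $T=L^8$.

Finally, a set $Z$ of live ports of one kind is \emph{$\theta$-dense} if every live port of the other kind sends weight between $\theta/2$ and $2\theta$ to $Z$. For such $Z$, the operator $\Pi_Z$ first moves the charge of the ports of the same kind as $Z$ by $P$. Then it sends the charge of every port of the other kind to its neighbours in $Z$, in proportion to the weights.

\begin{obs}\label{obs:move}
We have $\|P^tb\|\le2\|b\|$ for all $t$, $\|\Pi_Zb\|\le6\|b\|/\theta$ and $\|P\Pi_Zb\|\le14\|b\|$. If $\|b\|\le d^{-0.37}$ and $\theta\ge1/(4JL)$, then $b-Pb$, $b-Sb$ and $b-\Pi_Zb$ are $d^{-0.35}$-routable.
\end{obs}

\begin{proof}
The first bound holds because $P$ fixes the charge $v\mapsto x(v)$. The second move of $\Pi_Z$ sends at most $(6\|b\|/\theta)x(e)$ along an arc $e$, which gives the other two. In all, each of the three operators sends $O(T+1/\theta)\|b\|x(e)$ along $e$.
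\end{proof}

The charge we wish to remove is $q=\dv(\hat x-x)$. Let $q_1$ and $q_2$ be its restrictions to the waiting and the ready ports, extended by zero. Put $\chi(v)=1-\rho$ if $v$ is waiting and $\chi(v)=-\rho$ if $v$ is ready, and let $\zeta(v)=\sigma(v)x(v)\chi(v)$.

For an arc $wu$, the number $\chi(w)\chi(u)/\rho$ depends only on the two labels. Denote it by $\kappa_1(\ell(w),\ell(u))$, and put $\kappa_2=g-1-\kappa_1$. Both matrices have entries in $[-2L,2L]$, and all their rows and columns have average $0$. For every live port $v$,
\[
\sigma(v)q_1(v)=(\rho+\chi(v))\sum_u x(vu)\frac{\chi(u)}{\rho}
=\sum_u x(vu)\chi(u)+\sum_u x(vu)\frac{\chi(v)\chi(u)}{\rho}.
\]
Therefore, for any labelling,
\begin{equation}\label{eq:q}
q_1=-P\zeta+\dv(x\kappa_1),\qquad q_2=P\zeta+\dv(x\kappa_2).
\end{equation}

For a function $f$ on $W$, put $\D_z(f)=\sum_u x(zu)(f(z)-f(u))^2$ and $\D(f)=\frac12\sum_z\D_z(f)$. Define $h_v$ by $(Sb)(v)=\sum_z h_v(z)b(z)$. Then $\sum_v h_v(z)=1$ and $\sum_z h_v(z)\le2$.

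The transpose $P^*$ is self-adjoint for the inner product $\langle f,f'\rangle=\sum_z x(z)f(z)f'(z)$, and its spectrum lies in $[-1,1]$. Moreover $\D(f)=\langle f,(I-P^*)f\rangle$, $h_v=((I+P^*)/2)^Tf_v$ and $\langle f_v,f_v\rangle\le3/d$. Since $(1-\lambda)((1+\lambda)/2)^{2T}\le1/T$ on $[-1,1]$, we get
\begin{equation}\label{eq:energy}
\D(f_v)\le6/d,\qquad \D(h_v)\le3/(dT).
\end{equation}

\subsection{Choosing the labels}

For each part we define a weighted graph, its \emph{lift}, which does not depend on the labelling. Its vertices are the pairs $(v,a)$, where $v$ is a live port and $a$ is a label that would put $v$ in this part. These pairs, for fixed $v$, form the \emph{fibre} of $v$. If $x(wu)>0$ and $g(a,b)>0$, we join $(w,a)$ to $(u,b)$ by an edge of weight $x(wu)$. The edges that come from one arc form a connected graph on its two fibres.

A vertex $(v,a)$ is \emph{present} if $v$ has label $a$ and type $0$. For a set $\Phi$ of vertices of the lift, let $\hull\Phi$ be the set of vertices that send weight at least $0.2L/d$ to $\Phi$. Let $\operatorname{cut}(\Phi)$ be the weight of the edges leaving $\hull\Phi$, and let $\operatorname{cut}_0(\Phi)$ be the weight of those among them that have both ends present.

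A set of ports, or of vertices of a lift, is \emph{linked} if it becomes connected when we join the elements whose ports are at distance at most $3$. At most $d^{O(s)}$ linked sets of size $s$ come within distance $3$ of a given port.

\begin{lemma}\label{lem:labels}
The labels and types can be chosen so that (A)--(D) hold in every team, and (E) holds.
\begin{itemize}
\item[(A)] The weight that a live port sends to the ports of any given label and type is within $d^{-0.48}$ of its expectation.
\item[(B)] For all live ports $z,v$, all $a\in[L]$ and $\kappa\in\{\kappa_1,\kappa_2\}$,
\[
\Bigl|\sum_u x(zu)\,\kappa(a,\ell(u))\bigl(f_v(z)-f_v(u)\bigr)\Bigr|\le d^{-0.45}\sqrt{\D_z(f_v)},
\]
where the arguments of $\kappa$ are exchanged if $z$ is an in-port.
\item[(C)] $\|S\dv(x\kappa)\|\le1/d$ for $\kappa\in\{\kappa_1,\kappa_2\}$.
\item[(D)] In each lift, every set $\Phi$ satisfies $\operatorname{cut}(\Phi)\le8L^2\bigl(\operatorname{cut}_0(\Phi)+6L^2|\Phi|\bigr)$.
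\item[(E)] Every port is waiting in at most $(1+\beta)d'+d^{0.7}$ colours. Every arc has positive weight and two waiting ports in at most $\frac12(d')^{1-c/3}$ colours. In the initial case, for every arc $wu$ the sum of $g(\ell(w),\ell(u))$ over the teams in which $w$ and $u$ are ready is at most $(1+2/p)N$.
\end{itemize}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:lll}. In the sparse case there is one variable for each strand of each team. In the initial case, all the choices made at one vertex form one variable.

\medskip\noindent\textbf{(A) and (B).} By Lemma~\ref{lem:conc}(b), each of these inequalities fails with probability at most $\exp(-d^{0.03})$. Each involves $O(d)$ variables, and (B) is trivial unless $z$ and $v$ are at distance at most $2$.

\medskip\noindent\textbf{(C).} Fix $v$ and $\kappa$. Write $h_v=\sum_{j\ge0}h_{v,j}$, where $h_{v,0}$ keeps the values above $d^{-20}$, and $h_{v,j}$ for $j\ge1$ keeps those in $(2^{-j}d^{-20},2^{1-j}d^{-20}]$. Positive values of $h_v$ are at least $(4d)^{-T-1}$, so fewer than $d$ of these functions are nonzero. By~\eqref{eq:div}, the value of $S\dv(x\kappa)$ at $v$ is $\sum_jY_j$, where
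\[
Y_j=\sum_{wu}x(wu)\,\kappa(\ell(w),\ell(u))\bigl(h_{v,j}(w)-h_{v,j}(u)\bigr).
\]
All terms have mean zero. As the rows and columns of $\kappa$ have average zero, two terms are uncorrelated unless their arcs join the same two strands. Two strands are joined by at most two arcs of positive weight. Also $\D(h_{v,0})\le2\D(h_v)+O(d^{-20})$. So~\eqref{eq:energy} gives
\[
\E Y_0^2=O\bigl(L^2\D(h_{v,0})/d\bigr)=O(d^{-2}L^{-6}),
\]
and $\Pr(|Y_0|>1/(2d))\le\exp(-L)$ by Lemma~\ref{lem:conc}(c).

For $j\ge1$, the label of a strand affects $Y_j$ by at most $4L\sum_z\bigl(h_{v,j}(z)+\sum_u x(zu)h_{v,j}(u)\bigr)$, where $z$ runs over its live ports. The squares of these numbers have sum $O(L^2\sum_z h_{v,j}(z)^2)=O(L^22^{-j}d^{-20})$. Hence $\Pr(|Y_j|>d^{-3})\le\exp(-2^jL)$ by Lemma~\ref{lem:conc}(b).

We give the event concerning $Y_j$ size $2^j$. The support of $h_{v,j}$ has at most $2^{j+1}d^{20}$ ports, and a port lies in it for at most $2^jd^{20}$ choices of $v$. So the counting conditions of Lemma~\ref{lem:lll} hold. If none of these events occurs, then (C) holds.

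\medskip\noindent\textbf{(D).} Split $\Phi$ into its maximal linked subsets $\Phi_i$. Then $\hull\Phi$ is the disjoint union of the sets $\hull{\Phi_i}$, and no edge joins two of them. Both sides of (D) are therefore additive, and we may assume that $\Phi$ is linked.

For an edge $e$ leaving $\hull\Phi$, let $I_e$ indicate that both its ends are present. Then $\E I_e=1/(4L^2)$, so $\mu=\E\operatorname{cut}_0(\Phi)$ equals $\operatorname{cut}(\Phi)/(4L^2)$. The edges whose indicators depend on a given strand have total weight at most $6L$. Apply Lemma~\ref{lem:conc}(d) to the functions $\exp(-I_e)$, taking as exponents the weights divided by $6L$. This gives
\[
\E\exp\bigl(-\operatorname{cut}_0(\Phi)/(6L)\bigr)\le\exp\bigl(-\mu/(12L)\bigr).
\]
By Markov's inequality, $\Pr(\operatorname{cut}_0(\Phi)<\mu/2-6L^2|\Phi|)\le\exp(-L|\Phi|)$. We give this event size $|\Phi|$. It involves only ports within distance $2$ of $\Phi$.

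\medskip\noindent\textbf{(E).} In the sparse case the first two quantities have means at most $(1+\beta)d'$ and $\rho^2d^{1-c/3}$. In the initial case we condition on the classes, which makes the teams independent. The two means are then at most $d'$ and $4k/p^3=2d'/p$. In both cases the second mean is at most $\frac14(d')^{1-c/3}$. At most $2d/m$ teams contribute, each at most $m$, so a deviation of $d^{0.7}$ has probability at most $2\exp(-d^{0.2})$.

The third quantity is zero if the ends of the arc have the same class. Otherwise, for a uniformly random team, $(\ell(w),\ell(u))$ is uniform among the $(1-1/p)L^2$ pairs $(a,b)$ with $\bar a\ne\bar b$. So the mean is at most $N/(1-1/p)$, and by Lemma~\ref{lem:conc}(a) the bound fails with probability at most $\exp(-\sqrt d)$.
\end{proof}

Fix such a choice. From now on the types never change, and neither do the labels of strands of type $0$.

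\subsection{Balancing the waiting ports}

The term $P\zeta$ in~\eqref{eq:q} is too large to be written off as a loss. We reduce it by making a few more ports wait. Each round of these promotions corrects the random error of the previous round.

\begin{lemma}\label{lem:balance}
One can change the labels of some strands of nonzero type from $a_0$ to $1$ or $L$, and find in each team a function $\delta\colon W\to[0,d^{-0.35}]$, so that the following hold for the new labels.
\begin{itemize}
\item[(i)] Every port $v$ is a live port of a relabelled strand in at most $d^{0.7}$ colours. The sum of $\delta(v)$ over the colours in which $v$ is live is $O(1)$.
\item[(ii)] In every team, the restriction of $q+\sigma\delta$ to either part, extended by zero, is $d^{-0.3}$-routable.
\end{itemize}
\end{lemma}

\begin{proof}
For $j\in[J]$, let $Z_j$ be the set of out-ports with label $a_0$ and type $2j-1$. Let $Z_j'$ be the set of in-ports with label $a_0$ and type $2j$. By (A), these sets are $1/(4JL)$-dense. Call their elements \emph{spare}. A strand has at most one spare port.

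To \emph{promote} a spare port $v$ is to relabel its strand with $L$ if $v$ is an out-port, and with $1$ if $v$ is an in-port. This makes $v$ waiting and adds $\sigma(v)x(v)$ to $\zeta(v)$. No other port changes its part. Give the spare ports $v$ of all teams independent uniform variables $\xi_v\in[0,1]$, and call the strand of $v$ \emph{marked} if $\xi_v\le d^{-0.4}$.

Let $\zeta_j$ be the value of $\zeta$ after $j$ rounds, and put $r_0=P\zeta_0$. By (A), $\|r_0\|\le d^{-0.45}$. In round $j\in[J]$, let $r^+\ge0$ and $r^-\ge0$ be the positive and negative parts of $r_{j-1}$, each truncated at $d^{-0.45}$. Put
\[
b_j=\Pi_{Z_j}r^--\Pi_{Z_j'}r^+ .
\]
For $v\in Z_j\cup Z_j'$ let $\pi_v=|b_j(v)|/x(v)$, and promote $v$ if $\xi_v\le\pi_v$. By Observation~\ref{obs:move} we have $\pi_v\le d^{-0.4}$, so only marked strands are relabelled. Given the earlier rounds, $\zeta_j-\zeta_{j-1}$ has mean $b_j$. We finish the round by setting
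\[
r_j=P(\zeta_j-\zeta_{j-1}-b_j).
\]

\begin{claim}\label{cl:r}
For every live port $v$ we have $\E|r_J(v)|=O(1/d)$, and $\Pr(|r_j(v)|>d^{-0.45})\le\exp(-\sqrt d)$ for all $j$.
\end{claim}

\begin{proof}
Given the earlier rounds, $r_j(v)$ is, up to sign, a centred sum of independent variables in $[0,2/d]$. Before centring, the sum has mean $(P|b_j|)(v)\le28d^{-0.45}$. The second assertion follows from Lemma~\ref{lem:conc}(a).

The conditional variance is at most $(2/d)(P|b_j|)(v)$. The matrices $P\Pi_{Z_j}$ and $P\Pi_{Z_j'}$ are not random, and they are nonnegative with row sums at most $14$. So $\alpha_j=\max_v\E|r_j(v)|$ satisfies $\alpha_j^2\le56\alpha_{j-1}/d$. As $\alpha_0\le1$, we get $d\alpha_J/56\le d^{2^{-J}}=O(1)$.
\end{proof}

Next we follow the effect of the promotions on $x\kappa$, for $\kappa\in\{\kappa_1,\kappa_2\}$. Let $(x\kappa)_0$ be its value before the first round. Process the spare ports one at a time, round by round. Let $I_y$ indicate that the spare port $y$ is promoted, and let $\psi_y$ be the change in $x\kappa$ that its promotion would cause at that moment. Then, for the final labels,
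\begin{equation}\label{eq:mart}
\dv(x\kappa)=\dv(x\kappa)_0+\dv\sum_y\pi_y\psi_y+Q_\kappa,\qquad
Q_\kappa=\sum_y(I_y-\pi_y)\dv\psi_y .
\end{equation}
We have $|\psi_y|\le4Lx$, and an arc is in the support of at most two functions $\psi_y$. So the middle term is $8Ld^{-0.4}$-routable.

\begin{claim}\label{cl:Q}
For every live port $v$ we have $\E|(PQ_\kappa)(v)|=O(1/d)$.
\end{claim}

\begin{proof}
The terms of $Q_\kappa$ are martingale differences, so
\[
\E\,(PQ_\kappa)(v)^2\le d^{-0.4}\sum_y\E\,(P\dv\psi_y)(v)^2 .
\]
By~\eqref{eq:div} and (B), each live port $z$ on the strand of $y$ contributes to $(P\dv\psi_y)(v)$ at most
\[
2d^{-0.45}\sqrt{\D_z(f_v)}+8L\sum_{u\text{ on a marked strand}}x(zu)\,|f_v(z)-f_v(u)|
\]
in absolute value. The marks are independent. By the Cauchy--Schwarz inequality, the last sum has second moment at most $(d^{-0.8}+2d^{-1.4})\D_z(f_v)$. Summing over $z$ and using~\eqref{eq:energy}, we get $\E\,(PQ_\kappa)(v)^2=O(L^2d^{-2.2})=O(d^{-2})$.
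\end{proof}

For $i=1,2$ put
\[
R_i=(-1)^ir_J+S\dv(x\kappa_i)_0+PQ_{\kappa_i}.
\]
By (C) and the two claims, $\E|R_i(v)|=O(1/d)$ for every live port $v$. Let $V_1$ and $V_1'$ be the sets of waiting out-ports and waiting in-ports of type $0$. Define $V_2$ and $V_2'$ in the same way for ready ports. By (A), the first two sets are $1/L$-dense and the last two are $1/2$-dense. With $R_i^+$ and $R_i^-$ the positive and negative parts of $R_i$, let
\[
\delta_i=\Pi_{V_i}R_i^-+\Pi_{V_i'}R_i^+,\qquad \delta=\delta_1+\delta_2 .
\]
Only ports of type $0$ can have $\delta(v)>0$. For them, $\E\delta(v)$ is $O(L/d)$ if $v$ is waiting and $O(1/d)$ if $v$ is ready. By (E) and (S3), the sum of $\E\delta(v)$ over all colours is at most an absolute constant $C\ge1$.

We now ask that, for every port $v$:
\begin{enumerate}
\item $|r_j(v)|\le d^{-0.45}$ for all $j$, in every team where $v$ is live;
\item $v$ sends weight at most $2d^{-0.4}$ to marked strands, in every team;
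\item $v$ is a live port of a marked strand in at most $d^{0.7}$ colours;
\item the sum of $\min\{\delta(v),d^{-0.35}\}$ over the colours where $v$ is live is at most $2C$.
\end{enumerate}
Each of these conditions fails with probability at most $\exp(-d^{0.1})$. For the first this is Claim~\ref{cl:r}. For the others it follows from Lemma~\ref{lem:conc}(a), since the teams are independent and $m\le d^{1/5}$. Each condition involves only variables within distance $O(J)$ of $v$, where we now also regard the two live ports of a strand as adjacent. By Lemma~\ref{lem:lll}, all the conditions can be met at once. Fix such an outcome.

By the first condition, no truncation took place. In round $j$, the charge $P\zeta_j-r_j$ increases by
\[
r_{j-1}+Pb_j=(r^+-\Pi_{Z_j'}r^+)-(r^--\Pi_{Z_j}r^-)-(b_j-Pb_j).
\]
So $P\zeta_J-r_J$ is $3Jd^{-0.35}$-routable, by Observation~\ref{obs:move}.

By (A) and the second condition, $\dv(x\kappa_i)_0$ and $\dv(x\kappa_i)$ have norm at most $d^{-0.39}$. Then~\eqref{eq:mart} gives $\|Q_{\kappa_i}\|\le3d^{-0.39}$. Hence $\|R_i\|\le d^{-0.38}$ and $\|\delta\|\le d^{-0.35}$, and (i) follows from the last two conditions.

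Finally, by~\eqref{eq:q}, \eqref{eq:mart} and Observation~\ref{obs:move}, both $q_i-R_i$ and
\[
R_i+\sigma\delta_i=(R_i^+-\Pi_{V_i'}R_i^+)-(R_i^--\Pi_{V_i}R_i^-)
\]
are $O(Jd^{-0.35})$-routable. Their sum is $q_i+\sigma\delta_i$, which proves (ii).
\end{proof}

\subsection{Cuts}

The labels are now final, and we identify each live port $v$ with the vertex $(v,\ell(v))$ in the lift of its part. Lemma~\ref{lem:balance} routes the charge using the old weights $x$, but only arcs with $\hat x>0$ are available to us. The next lemma bridges this gap. For a set $U$ contained in one part, put
\[
\omega(U)=\hat x(\partial U)+|U|/d .
\]

\begin{lemma}\label{lem:cuts}
Let $A$ be a part and let $U\subseteq A$.
\begin{itemize}
\item[(i)] There are $\Phi,\Psi\subseteq A$ with $U=(\hull\Phi\cap A)\mathbin\triangle\Psi$ and $|\Phi|+|\Psi|\le L^3\omega(U)$.
\item[(ii)] $|(q+\sigma\delta)(U)|\le\omega(U)/L^3$.
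\end{itemize}
\end{lemma}

\begin{proof}
(i) Put each present element of $U$ into $\Phi$ independently with probability $L^2/d$, and let $\Psi=U\mathbin\triangle(\hull\Phi\cap A)$. Call a port of $A$ \emph{exceptional} if the edges of the lift at this port that run between $U$ and $A\setminus U$ have weight at least $0.1/L$. The nonzero entries of $g$ exceed $1$, so at most $20L\,\hat x(\partial U)$ ports are exceptional.

By (A), every vertex of the lift sends weight at least $0.4/L$ to present vertices. So the expected weight that a non-exceptional port sends to $\Phi$ is at least $0.3L/d$ if the port is in $U$, and at most $0.1L/d$ otherwise. By Lemma~\ref{lem:conc}(a), such a port lies in $\Psi$ with probability $\exp(-\Omega(L))$. Only ports of $U$ and their neighbours, at most $3d|U|$ in all, can lie in $\Psi$. Therefore
\[
\E(|\Phi|+|\Psi|)\le L^2|U|/d+20L\,\hat x(\partial U)+|U|/d\le L^3\omega(U).
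\]

(ii) Take $\Phi$ and $\Psi$ from (i). An edge counted by $\operatorname{cut}_0(\Phi)$ leaves $U$ or has an end in $\Psi$. So $\operatorname{cut}_0(\Phi)\le\hat x(\partial U)+|\Psi|$, and (D) gives $\operatorname{cut}(\Phi)=O(L^7\omega(U))$.

Let $U^*$ consist of $U$ and of those ports of $W\setminus A$ whose fibre is contained in $\hull\Phi$. Consider an arc of positive weight $x$ such that none of its edges in the lift leaves $\hull\Phi$. By connectivity, its two fibres lie both inside or both outside $\hull\Phi$. So the arc is not in $\partial U^*$, unless it has a port in $\Psi$. It follows that
\[
x(\partial U^*)\le\operatorname{cut}(\Phi)+|\Psi|\le L^8\omega(U).
\]
Since $U^*\cap A=U$, Lemma~\ref{lem:balance}(ii) and~\eqref{eq:div} give $|(q+\sigma\delta)(U)|\le d^{-0.3}L^8\omega(U)\le\omega(U)/L^3$.
\end{proof}

\subsection{Distributing the arcs}

Each arc $e$ now independently chooses at most one team as its \emph{owner}. A team in which both ports of $e$ are ready is chosen with probability $K\hat x(e)$, and no other team is chosen. Let $\nu(e)$ be the probability that $e$ has no owner.

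We check that this is well defined. In the sparse case the probabilities have sum at most $2KLd^{-c/3}\le L^{-2}$. In the initial case, (E) and Lemma~\ref{lem:balance}(i) bound the sum by
\[
\frac Kk\Bigl((1+2/p)N+2Ld^{0.7}/m\Bigr)\le(1-3/p)(1+3/p)\le1 .
\]
In that case $\nu(e)=1$ whenever $e$ has two waiting ports in some team, by Observation~\ref{obs:class}.

In each team define new weights $\hat y$ as follows. If the team owns $e$, then $\hat y(e)=1/K$. If $e$ has two waiting ports and no owner, then $\hat y(e)=\hat x(e)/\nu(e)$. Otherwise $\hat y(e)=0$. Within a team, the values $\hat y(e)$ are independent, lie in $[0,1/K]$ and have means $\hat x(e)$.

\begin{lemma}\label{lem:own}
The owners can be chosen so that every team has weights $y$ with $|y-\hat y|\le2L^{-2}\hat y$ and
\[
x(v)-\delta(v)-2/d\le y(v)\le x(v)\qquad\text{for every live port } v.
\]
\end{lemma}

\begin{proof}
Consider a team, a part $A$ and sets $\Phi,\Psi\subseteq A$. Put $s=|\Phi|+|\Psi|$ and $U=(\hull\Phi\cap A)\mathbin\triangle\Psi$. Divide $\partial U$ into two sets, according to the kind of the port that an arc has in $U$. We ask that each of these two sets $B$ satisfy
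\begin{equation}\label{eq:sample}
|\hat y(B)-\hat x(B)|\le\hat x(B)/L^3+s/L^6 .
\end{equation}
As in the proof of (D), it is enough to ensure this when $\Phi\cup\Psi$ is linked, since the general case follows by adding up over the maximal linked subsets. By Lemma~\ref{lem:conc}(a) and~\eqref{eq:par}, inequality~\eqref{eq:sample} fails with probability at most $2\exp(-Ks/(3L^9))\le\exp(-Ls)$. We give this event size $s$. It involves $O(sd^2)$ arcs, and an arc has positive weight in at most $2d$ teams. So Lemma~\ref{lem:lll} gives a choice of owners for which~\eqref{eq:sample} always holds.

By Lemma~\ref{lem:cuts}(i), every $U\subseteq A$ then satisfies
\[
|(\dv(\hat y-\hat x))(U)|\le3\omega(U)/L^3\quad\text{and}\quad
\hat y(\partial U)\ge\hat x(\partial U)-3\omega(U)/L^3 .
\]
Put $b=\dv(\hat y-x)+\sigma\delta=\dv(\hat y-\hat x)+q+\sigma\delta$. With Lemma~\ref{lem:cuts}(ii) we obtain
\[
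|b(U)|\le4\omega(U)/L^3\le L^{-2}\bigl(\hat y(\partial U)+|U|/d\bigr).
\]
Apply Lemma~\ref{lem:flow} in each part. It gives $\varphi$ with $|\varphi|\le L^{-2}\hat y$ such that $(\hat y-\varphi)(v)$ is within $1/(dL^2)$ of $x(v)-\delta(v)$ for every live port $v$. Take $y=(1-1/d)(\hat y-\varphi)$.
\end{proof}

It remains to round the weights between ready ports, for all teams simultaneously. Form a network with a source, a sink, a node for each port $v$, and a node $(i,v)$ for each team $i$ in which $v$ is ready. For each arc $wu$ owned by team $i$, send $m\,y(wu)$ units along the path
\[
\text{source}\to w\to(i,w)\to(i,u)\to u\to\text{sink}.
\]
By~\eqref{eq:par}, the middle edge of this path carries at most $1$. At most $m$ units pass through each node $(i,v)$. By the integrality theorem for flows, there is an integral flow whose value on every edge is the floor or the ceiling of the present one.

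This flow gives each team a set of its own arcs, with at most $m$ arcs at every port. By K\H onig's theorem the set splits into $m$ matchings of ports. We add one matching to the forest of each colour of the team. Every new arc leads from the end of a strand to the start of a strand with a larger label, so we again have directed linear forests.

In each colour, the new live ports are the waiting ports, and the new weights are the values of $y$ between them. We verify that this is the required state.
\begin{itemize}
\item Condition (S1) holds because an arc added to a forest has a unique owner, while an arc of positive new weight has none.
\item Each positive new weight lies between $(1-4L^{-2})x(e)L/2$ and $(1+4L^{-2})x(e)L/2$. The total weight at a live port has not increased, and has dropped by at most $d^{-0.35}+4/d$. This gives (S2) with order $d'$ and tolerance $\beta+1/L$.
\item By (E) and Lemma~\ref{lem:balance}(i), a port is live in at most $(1+\beta)d'+2d^{0.7}$ colours, which gives (S3). For the same reason an arc has positive weight in at most $\frac12(d')^{1-c/3}+2d^{0.7}$ colours, so the state is sparse.
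\item The number of colours that newly cover a port $v$ is at least $\sum y(v)-1$, where the sum is over the colours in which $v$ is ready. Hence, apart from the increase of at most $4$ at the start, the loss of $v$ grows by at most $1+\sum(\delta(v)+2/d)$, summed over the colours in which $v$ was live. By Lemma~\ref{lem:balance}(i) and (S3), this is $O(1)$.
\end{itemize}
This completes the proof of Lemma~\ref{lem:step}. \qed

\section{Conclusion}

We have proved Conjecture~\ref{lac} up to an additive term $O((\log\log\Delta)^2)$. The conjecture itself remains open. Our constants are very large, so the result says nothing about small degrees, such as the planar case $\Delta=7$ left open in~\cite{BCKP}.

The two factors $\log\log\Delta$ have different origins. One counts the applications of Lemma~\ref{lem:step}. Each pays a constant for the arcs that would close a strand and for the last round of promotions. The other counts how often we start afresh on the leftover arcs. To obtain $\Delta/2+O(1)$ for all graphs by this method, one would have to make the losses of successive steps summable and to absorb the leftover arcs into the forests already under construction.

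\end{document}
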